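\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\ii{\mathrm i}
\def\e{\mathrm e}
\def\dd{\,\mathrm d}
\def\Re{\operatorname{Re}}
\def\ov{\overline}
\def\wt{\widetilde}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Global Solutions of the Focusing Nonlinear Schr\"odinger Equation with Step-like and Non-decaying Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the focusing cubic nonlinear Schr\"odinger equation on the line is globally well-posed in the modulation space $M_{\infty,1}$, whose elements need not decay or be differentiable. The amplitude of every solution grows at most linearly in time, and this rate is attained. The flow extends continuously to $M_{\infty,q}$ if and only if $q\le2$. As a consequence, step-like initial data with
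\[
u_0-u_e^\ell\in L^2(\R^-),\qquad u_0-u_e^r\in L^2(\R^+),
\]
where $u_e^\ell$ and $u_e^r$ are arbitrary elliptic travelling waves, generate a unique global solution with the same asymptotic states. No condition is placed on the spectrum of the Lax operator.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\ii u_t+\tfrac12u_{xx}+|u|^2u=0,\qquad u(x,0)=u_0(x),\qquad x,t\in\R,
\end{equation}
when $u_0$ does not vanish at infinity. Zakharov and Shabat \cite{ZS} showed that \eqref{nls} expresses the compatibility of the Lax pair
\begin{subequations}\label{lax}
\begin{align}
W_x&=\mathcal LW, &\mathcal L&=-\ii z\sigma_3+U,\label{zs}\\
W_t&=\mathcal BW, &\mathcal B&=-\ii z^2\sigma_3+zU-\tfrac\ii2\sigma_3(U^2-U_x),
\end{align}
\end{subequations}
where $z\in\C$, $U=\begin{psmallmatrix}0&u\\-\bar u&0\end{psmallmatrix}$ and $\sigma_3=\operatorname{diag}(1,-1)$.

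For non-decaying data the mass and the energy are infinite, so the usual proof of global existence does not apply. Inverse scattering on a plane wave background was developed by Biondini and Kova\v ci\v c \cite{BK} and by Bilman and Miller \cite{BM}. Grava, Jenkins, Zhang and Zhang \cite{GJZZ} treated the step-like data
\begin{equation}\label{step}
u_0(x)\to\begin{cases}u_e^\ell(x,0)&\text{as }x\to-\infty,\\ u_e^r(x,0)&\text{as }x\to+\infty,\end{cases}
\end{equation}
where $u_e^\ell,u_e^r$ are elliptic travelling waves. From a Riemann--Hilbert problem they obtain a solution for the exact step and for perturbations of class $\mathcal W^{4,1}$. They assume that the scattering coefficient $a(z)$ has no zeros and that the spectral bands avoid $\R$. Bands crossing $\R$ are considered in \cite{GJZZ2}.

Global existence for bounded data with no prescribed background was raised as a problem in \cite{DSS,K23}. The natural space for the local theory is the modulation space $M_{\infty,1}$ \cite{BO}. Three recent results are the closest to ours.
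\begin{itemize}
\item Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global solutions, for both signs of the nonlinearity, from data with five bounded derivatives. They proved global well-posedness in $M^5_{\infty,1}$, the space with five derivatives in $M_{\infty,1}$. Their bounds come from compactness and give no growth rate.
\item Klaus \cite{K26} proved global well-posedness of the \emph{defocusing} equation in $M_{\infty,1}$. He points out that his argument does not cover the focusing sign.
\item Athanassoulis \cite{A} proved global well-posedness of \eqref{nls} for $u_0\in L^\infty$ with $u_0'\in L^2$, with an exponential bound on the amplitude. These data form a subspace of $M_{\infty,1}$ that excludes elliptic backgrounds. His method does not use integrability.
\end{itemize}
Here we settle the focusing problem in $M_{\infty,1}$, find the sharp growth rate, and determine the full range of $q$ for which the flow extends to $M_{\infty,q}$.

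\paragraph{Notational conventions.}
We always write $z=\xi+\ii\eta$ and $\br s=(1+s^2)^{1/2}$. For a matrix, $|\cdot|$ is the operator norm and $\dagger$ is the conjugate transpose. Fix an even real $\varphi\in C_c^\infty(-1,1)$ with integral one. We say that $\e^{-2\ii sx}$ has \emph{frequency} $s$, and we let $\square_\xi$ be the Fourier multiplier acting on it by $\varphi(s-\xi)$. Thus $\int\square_\xi\dd\xi$ is the identity. The space $M_{p,q}$ has the norm
\[
\|f\|_{p,q}=\big\|\,\|\square_\xi f\|_{L^p}\big\|_{L^q_\xi}.
\]
A function $c$ is an \emph{envelope} of $f$ if $\|\square_\xi f\|_\infty\le c(\xi)$ for all $\xi$. For instance, $C\|f\|_{C_b^2}\br\xi^{-2}$ is an envelope. For $p\in\{2,\infty\}$ and $1\le q\le2$ we use the standard inequalities
\begin{gather}
\|f\|_p\le\|f\|_{p,1},\quad \|f\|_{2,2}\asymp\|f\|_2,\quad
\|f\|_{\infty,2}+\big\|\,\|f\|_{L^2(x,x+1)}\big\|_{L^p_x}\lesssim\|f\|_{p,2}\lesssim\|f\|_{p,q},\label{embed}\\
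\|fg\|_{p,q}\lesssim\min\big(\|f\|_{\infty,1}\|g\|_{p,q},\ \|f\|_{p,1}\|g\|_{\infty,q}\big).\label{product}
\end{gather}
They follow from the inequalities of Bernstein and Young and from Plancherel's theorem. Solutions are understood in the sense of Duhamel's formula. The Schr\"odinger group is strongly continuous on the algebra $M_{\infty,1}$, so solutions in $C([-T,T];M_{\infty,1})$ are unique by Gronwall's inequality; see \cite{BO,K23}.

\subsection{Statement of the results}

Our first result gives existence and a bound on the amplitude.

\begin{theorem}\label{thm1}
For every $u_0\in M_{\infty,1}$, equation \eqref{nls} has a unique solution $u(t)=S_tu_0$ in $C(\R;M_{\infty,1})$. There is an absolute constant $C$ such that
\begin{equation}\label{linear}
\|u(t)\|_\infty\le CA\,(1+A^2|t|),\qquad A=\max(1,\|u_0\|_{\infty,1}).
\end{equation}
\end{theorem}

The linear rate is attained arbitrarily close to the plane wave.

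\begin{theorem}\label{thm2}
There is $L>0$ with the following property. For every $\delta>0$ there is a smooth $u_0$, with $\|u_0-1\|_{C_b^2}<\delta$ and $u_0(x)\to1$ as $x\to\pm\infty$, such that $\|S_tu_0\|_\infty\ge t/L-1$ for all sufficiently large $t$.
\end{theorem}

The space $M_{\infty,1}$ is dense in $M_{\infty,q}$ for $q<\infty$. The next theorem determines when the flow extends.

\begin{theorem}\label{thm3}
If $1\le q\le2$, then $S_t$ extends uniquely to a jointly continuous flow on $M_{\infty,q}$. If $\|u_0\|_{\infty,q},\|v_0\|_{\infty,q}\le A$, then
\begin{equation}\label{lip}
\|S_tu_0-S_tv_0\|_{p,q}\le C_A\e^{C_A|t|}\|u_0-v_0\|_{p,q},\qquad p\in\{2,\infty\}.
\end{equation}
If $q>2$, then for all small $t>0$ the map $S_t$ is discontinuous from the $M_{\infty,q}$ topology into distributions.
\end{theorem}

The space $M_{\infty,2}$ contains $M_{\infty,1}+L^2(\R)+L^2(\mathbb T)$, and hence discontinuous steps. To state the consequence for \eqref{step}, let $u_e^\ell,u_e^r$ be any two solutions of the NLS equation whose derivatives of all orders $\ge0$ are bounded on each strip $\R\times[-T,T]$. All elliptic travelling waves qualify. Take a smooth $\chi(x)$ equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$, and set $u_b=(1-\chi)u_e^\ell+\chi u_e^r$.

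\begin{corollary}\label{cor}
If $u_0-u_b(\cdot,0)\in L^2(\R)$, then \eqref{nls} has a unique solution with
\[
u-u_b\in C(\R;L^2)\cap L^4_{\rm loc}(\R;L^\infty).
\]
If $u_0-u_b(\cdot,0)\in H^k$ for an integer $k\ge1$, then $u-u_b\in C(\R;H^k)$ and \eqref{linear} holds. For $k\ge3$ the solution is classical.
\end{corollary}

\begin{remark}
Since $\mathcal W^{4,1}\subset H^3$, Corollary~\ref{cor} contains the existence result of \cite{GJZZ} for $\mathcal W^{4,1}$ perturbations. It allows eigenvalues, spectral singularities and any configuration of bands. We do not describe the scattering data in this generality, and we do not study the smoothing of the exact step. For general data in $M_{\infty,q}$ with $q>1$, the solution is characterized only as the limit of $M_{\infty,1}$ solutions.
\end{remark}

We follow Zhou \cite{Z} and Bilman and Miller \cite{BM} in using Jost solutions away from the spectrum and entire solutions near it. Weyl functions are also the starting point of \cite{KWXZ,K26}, and our matrix $P$ is essentially the diagonal Green's function used in \cite{HKV}. The new step is to normalize the entire solution at the moving point $x+2t\xi$, from which a wave of frequency $\xi$ travels to $(x,t)$, and to bound it by the maximum principle. This uses the unitarity of the Lax flow for real $z$, which is special to the focusing sign. Averaging over the normalization point then gives an additive Riemann--Hilbert problem with a controlled jump.

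The paper is arranged as follows. Section~\ref{s:pert} describes the Jost solutions at $t=0$, and Section~\ref{s:time} transports them in time. Section~\ref{s:rhp} proves the bounds in $M_{p,q}$, and Section~\ref{s:amp} proves the amplitude bound. In Section~\ref{s:proofs} we deduce the results above. The perturbative estimates are proved in the Appendix.

\section{Perturbative argument}\label{s:pert}

In Sections~\ref{s:pert}--\ref{s:amp}, $u$ is a solution with Schwartz initial data. Such solutions are global, remain Schwartz and depend smoothly on their data. Decay will be used only qualitatively: the constants denoted by $C$ or implied by $\lesssim$ are absolute, while those in $\mathcal O(\cdot)$ may depend on $u$.

Let $c\not\equiv0$ be an envelope of $u_0$, and put
\[
c_1=c*\br\cdot^{-1},\qquad c_2=c*\br\cdot^{-2}.
\]
Young's inequality gives $\|c_2\|_q\lesssim\|c\|_q$ and, for fixed $r>q$, $\|c_1\|_r\lesssim\|c\|_q$.

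We use two small constants. The first, $h_0\le1/8$, is chosen in the proof of Proposition~\ref{p:transport}, and no implicit constant before that point depends on it. The second, $\epsilon$, is then taken sufficiently small. Scaling will remove the following smallness assumption.

\begin{assumption}\label{ass}
We have $\|c\|_2\le\epsilon$, $T\ge2h_0^{-2}$ and $|t|\le T$. One of the following choices is made.
\begin{itemize}
\item[(I)] $\mathcal H(z)\equiv h_0^2$.
\item[(II)] In addition $\|c\|_1\le\epsilon$, and
\[
\mathcal H(z)=\frac1T+B(z),\qquad B(z)=\int_\R\frac{(1+\eta)\,c_1(s)^{4/3}}{(\xi-s)^2+(1+\eta)^2}\dd s .
\]
\end{itemize}
\end{assumption}

Case (I) is used for well-posedness and case (II) for the amplitude. In both cases we define
\[
h(\xi)=\mathcal H(\xi)^{1/2},\qquad \gamma=c_1/h,\qquad \Omega=\{z:\eta>h(\xi)\}.
\]
The functions $\mathcal H$ and $B$ are positive and harmonic for $\eta>-1$. By Harnack's inequality they change by at most a bounded factor over unit distances in $\ov{\C^+}$. The functions $c_1$, $h$ and $\gamma$ have the same property on $\R$.

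\begin{lemma}\label{l:h}
We have $T^{-1/2}\le h\le h_0$, and $\|\gamma\|_\infty\to0$ as $\epsilon\to0$, uniformly in $c$ and $T$. Moreover,
\begin{equation}\label{hint}
\int_\R\frac{h(s)\gamma(s)^2}{|s-\xi|+h(\xi)}\dd s\lesssim h(\xi).
\end{equation}
\end{lemma}

\begin{proof}
In case (I), $\gamma\lesssim\epsilon/h_0$. By Cauchy--Schwarz the integral is at most $Ch_0^{-3/2}\|c_1\|_4^2$, which is less than $h_0$ for small $\epsilon$.

In case (II), $c_1^{4/3}\lesssim B\lesssim\epsilon^{4/3}$ on $\R$. Hence $h\le h_0$, $\gamma\lesssim c_1^{1/3}\lesssim\epsilon^{1/3}$ and $h\gamma^2\lesssim c_1^{4/3}\lesssim h^2$. The range $|s-\xi|\le1$ contributes at most $Ch^2\log(2/h)\lesssim h$ to \eqref{hint}. By Cauchy--Schwarz the rest is at most $C\|c_1^{4/3}\|_1^{1/2}B(\xi)^{1/2}\lesssim h(\xi)$.
\end{proof}

Set $\theta=xz+tz^2$. Let $W_1^\ell$ and $W_2^r$ be the Jost solutions of \eqref{lax}, defined for $z\in\ov{\C^+}$ by
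\[
\e^{\ii\theta}W_1^\ell\to(1,0)^\intercal\quad(x\to-\infty),\qquad
\e^{-\ii\theta}W_2^r\to(0,1)^\intercal\quad(x\to+\infty).
\]
We recall their classical properties \cite{FT}. The normalized columns are bounded, continuous in $\ov{\C^+}$ and analytic in $\C^+$. They have asymptotic expansions in $1/z$, uniform in $x$, with leading terms $(1,0)^\intercal$ and $(0,1)^\intercal$. The expansions can be differentiated in $x$ and along smooth families of Schwartz solutions. Finally, $a(z)=\det[W_1^\ell,W_2^r]$ is independent of $(x,t)$.

For $z\notin\R$, let $R_z=(\partial_y+2\ii z)^{-1}$. The next proposition is proved in Appendix~\ref{a:weyl}.

\begin{proposition}\label{p:weyl}
For $|\eta|\ge h(\xi)$, the equation $\beta=R_z(u_0+\bar u_0\beta^2)$ has a solution $\beta(y,z)$ with
\begin{equation}\label{beta}
\|\beta\|_{\infty,1}\lesssim\gamma(\xi),\qquad \|\beta-R_zu_0\|_{\infty,1}\lesssim\gamma(\xi)^2 .
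\end{equation}
For $z\in\ov\Omega$, put $\alpha(y,z)=-\ov{\beta(y,\bar z)}$ and
\[
Q=\frac1{\sqrt{1-\alpha\beta}}\begin{pmatrix}1&\beta\\ \alpha&1\end{pmatrix},\qquad
\Lambda(y,z)=\frac12\int_{-\infty}^yu_0\alpha-\frac12\int_y^\infty\bar u_0\beta .
\]
These functions are analytic in $\Omega$ and continuous up to the boundary. The function $a$ has no zeros in $\ov\Omega$, and the unimodular solution $\Psi=a^{-1/2}[W_1^\ell,W_2^r]$ satisfies
\begin{equation}\label{Psi0}
\Psi(y,0;z)=Q(y,z)\,\e^{(-\ii zy+\Lambda(y,z))\sigma_3}.
\end{equation}
The functions $\Psi\e^{\ii\theta\sigma_3}-I$ and $\Lambda$ are $\mathcal O(1/|z|)$ in $\ov\Omega$. Finally,
\begin{align}
|\Lambda(y+r,z)-\Lambda(y,z)|&\lesssim c_1(\xi)\br r,\label{Lam}\\
|\Re\Lambda(y+r,z)-\Re\Lambda(y,z)|&\lesssim\gamma(\xi)^2(1+\eta|r|).\label{ReLam}
\end{align}
\end{proposition}

\section{Time evolution}\label{s:time}

Fix $(x,t)$. Let $\Phi(y,z)$ be the transfer matrix of \eqref{lax} from $(y,0)$ to $(x,t)$, so that every solution satisfies $W(x,t)=\Phi(y,z)W(y,0)$. It is entire in $z$ and unimodular, and $\Phi(y,\bar z)^\dagger=\Phi(y,z)^{-1}$. In particular $|\Phi^{-1}|=|\Phi|\ge1$, and $\Phi$ is unitary for real $z$. The Hermitian part of $\mathcal L$ is $\eta\sigma_3$, so
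\begin{equation}\label{shift}
|\Phi(y+r,z)|\le\e^{|\eta r|}|\Phi(y,z)|.
\end{equation}
We define
\[
y_\xi=x+2t\xi,\qquad F(z)=\log|\Phi(y_\xi,z)|.
\]
Along the segment from $(y_\xi,0)$ to $(x,t)$, the system \eqref{lax} has the generator $\mathcal B-2\xi\mathcal L$, whose Hermitian part is $\ii\eta U$. Hence
\begin{equation}\label{crude}
F(z)\le|\eta|\,T\sup_{|t'|\le T}\|u(t')\|_\infty .
\end{equation}
The key estimate replaces the right-hand side by a quantity determined by the envelope of $u_0$.

\begin{proposition}\label{p:transport}
Under Assumption~\ref{ass}, $F(z)\lesssim Th(\xi)^2$ for $0\le\eta\le4h(\xi)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a scalar normalization.}
Let $g$ be the bounded harmonic function in $\Omega$ with boundary values $\Re\Lambda(y_\xi,z)$. We claim that
\begin{equation}\label{g}
|g(z)-\Re\Lambda(y_\xi,z)|\lesssim T\eta h(\xi),\qquad z\in\ov\Omega.
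\end{equation}
Fix $\xi_0$. The function $g-\Re\Lambda(y_{\xi_0},\cdot)$ is bounded and harmonic in $\Omega$. By \eqref{ReLam}, its modulus at the boundary point $s+\ii h(s)$ is at most $C\phi(s)$, where
\[
\phi(s)=1+Th(s)\gamma(s)^2|s-\xi_0|.
\]
Let $\mathcal P\phi$ be the Poisson integral of $\phi$ in $\C^+$. On the interval of length $h(s)$ that starts at $s$ and points away from $\xi_0$, we have $\phi\gtrsim\phi(s)$. Therefore $\mathcal P\phi(s+\ii h(s))\gtrsim\phi(s)$. The maximum principle gives $|g-\Re\Lambda(y_{\xi_0},\cdot)|\lesssim\mathcal P\phi$ in $\Omega$. For $\eta\ge h(\xi_0)$, \eqref{hint} and $Th^2\ge1$ give
\[
\mathcal P\phi(\xi_0+\ii\eta)\lesssim1+T\eta\int_\R\frac{h(s)\gamma(s)^2}{|s-\xi_0|+\eta}\dd s\lesssim T\eta h(\xi_0).
\]
This proves \eqref{g}.

\emph{Step 2: the maximum principle in $\Omega$.}
Put $Y=\Psi(x,t;z)\e^{(\ii\theta-g)\sigma_3}$. Completing $g$ to an analytic function multiplies $Y$ by a unitary matrix. Thus $\log|Y|$ is subharmonic in $\Omega$, and it is bounded by Proposition~\ref{p:weyl}. By \eqref{Psi0},
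\[
Y=\Phi(y_\xi,z)\,Q(y_\xi,z)\,\e^{(\ii\theta-\ii zy_\xi+\Lambda(y_\xi,z)-g)\sigma_3}.
\]
The quantity $\theta-zy_\xi=-t|z|^2$ is real. So \eqref{beta} and \eqref{g} yield
\begin{equation}\label{YF}
\big|\log|Y(z)|-F(z)\big|\lesssim T\eta h(\xi),\qquad z\in\ov\Omega.
\end{equation}
Set
\[
m=\sup\big\{F(z)/(Th(\xi)^2):\ 0\le\eta\le h(\xi)\big\},
\]
which is finite by \eqref{crude}. By \eqref{YF}, $\log|Y|\le C(m+1)T\mathcal H$ on $\partial\Omega$. Since $\mathcal H$ is positive and harmonic, the same inequality holds in $\Omega$. We apply \eqref{YF} again in $\Omega$, and the definition of $m$ below $\Omega$, to get
\begin{equation}\label{Fm}
F(z)\lesssim(m+1)Th(\xi)^2+T\eta h(\xi),\qquad 0\le\eta\le1.
\end{equation}

\emph{Step 3: the maximum principle near $\R$.}
Fix $\xi_0$ and write $h_*=h(\xi_0)$. The function $\log|\Phi(y_{\xi_0},z)|$ is subharmonic and vanishes on $\R$. Consider the upper half-disc with centre $\xi_0$ and radius $h_*/h_0\le1$. On its circular boundary, \eqref{shift} and \eqref{Fm} give
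\[
\log|\Phi(y_{\xi_0},z)|\le F(z)+2T\eta|\xi-\xi_0|\le C_*(m+h_0^{-2})Th_*^2,
\]
with $C_*$ independent of $h_0$. The harmonic measure of this arc at $\xi_0+\ii\eta_0$, $0\le\eta_0\le h_*$, is $\frac4\pi\arctan(h_0\eta_0/h_*)\le2h_0$. It follows that
\[
m\le2h_0C_*(m+h_0^{-2}).
\]
We now fix $h_0\le1/(4C_*)$. Then $m\le h_0^{-2}$, and \eqref{Fm} finishes the proof.
\end{proof}

\subsection{Averaging over the normalization point}

For $z\in\ov\Omega$ define $P=\Psi\sigma_3\Psi^{-1}$, evaluated at $(x,t)$, and extend it by $P(\bar z)=P(z)^\dagger$. In both half-planes $P=\sigma_3+\mathcal O(1/|z|)$, $\operatorname{tr}P=0$, $P^2=I$ and $P_x=[\mathcal L,P]$. In components,
\begin{equation}\label{Peq}
(\partial_x+2\ii z)P_{12}=-2uP_{11},\quad(\partial_x-2\ii z)P_{21}=-2\bar uP_{11},\quad P_{11}^2+P_{12}P_{21}=1 .
\end{equation}
We compare $P$ with the entire function
\[
\wt P(z)=\int_\R\Phi(y,z)\sigma_3\Phi(y,z)^{-1}\mathcal G_z(y)\dd y,\qquad
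\mathcal G_z(y)=\frac{\e^{-(y-x-2tz)^2/4T}}{\sqrt{4\pi T}} .
\]
The weight $\mathcal G_z$ has integral one and is positive for real $z$. Writing $y=y_\xi+r$, we have
\begin{equation}\label{gauss}
\int_\R\e^{b|r|}|\mathcal G_z|\dd r\le2\e^{T(b^2+\eta^2)},\qquad b\ge0.
\end{equation}
With \eqref{shift}, this gives
\begin{equation}\label{Ptilde}
\wt P(\bar z)=\wt P(z)^\dagger,\qquad|\wt P|\le1\ \text{ on }\R,\qquad|\wt P(z)|\le2\e^{2F(z)+5T\eta^2}.
\end{equation}
By \eqref{crude}, $\wt P$ is bounded on every horizontal strip.

For a matrix function $E(y)$, put
\[
\mathcal A_z[E](x)=\int_\R(\Phi Q)(y,z)\,E(y)\,(\Phi Q)(y,z)^{-1}\,\mathcal G_z(y)\dd y .
\]

\begin{lemma}\label{l:average}
Let $p\in\{2,\infty\}$ and $h\le\eta\le4h$, where $h=h(\xi)$. If
$E=\begin{psmallmatrix}0&R_zf\\ \pm\ov{R_{\bar z}f}&0\end{psmallmatrix}+E'$, then
\[
\|\mathcal A_z[E]\|_{L^p_x}\le\e^{CTh^2}\Big(\frac1h\int_\R\frac{\|\square_sf\|_p}{\br{s-\xi}^2}\dd s+\|E'\|_p+\gamma(\xi)\|E\|_p\Big).
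\]
\end{lemma}

\begin{proof}
The product $\Phi(y,z)\Psi(y,0;z)$ does not depend on $y$. Hence, by \eqref{Psi0},
\[
(\Phi Q)(y_\xi+r,z)=Z\,\e^{(\ii zr-\Delta)\sigma_3},\qquad Z=(\Phi Q)(y_\xi,z),\quad\Delta=\Lambda(y_\xi+r,z)-\Lambda(y_\xi,z).
\]
Proposition~\ref{p:transport} gives $|Z^{\pm1}|\le\e^{CTh^2}$ uniformly in $x$, so we may discard the conjugation by $Z$.

By \eqref{Lam}, $|\Delta|\lesssim\gamma(1+h|r|)$. Replacing $\Delta$ by $0$ and then dropping $E'$ changes the integrand by at most
\[
C\e^{Ch|r|}\big(\gamma|E|+|E'|\big)(y_\xi+r)\,|\mathcal G_z| .
\]
By \eqref{gauss} and Minkowski's inequality, this accounts for the last two terms of the estimate.

What remains is off-diagonal, with $(1,2)$ entry
\[
\int_\R(R_zf)(y_\xi+r)\,\e^{2\ii\xi r}k(r)\dd r,\qquad k(r)=\frac{\e^{-2\eta r-(r-2\ii t\eta)^2/4T}}{\sqrt{4\pi T}} .
\]
Here $\|k\|_1+\|k''\|_1\le\e^{CTh^2}$. Write $f=\int\square_sf\dd s$, use $\|R_z\|_{L^p\to L^p}\le1/(2h)$, and integrate by parts twice when $|s-\xi|\ge2$. This gives the first term. Up to sign, the $(2,1)$ entry is the complex conjugate of the same expression at $\bar z$.
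\end{proof}

Since $P=(\Phi Q)\sigma_3(\Phi Q)^{-1}$ for every $y$, we have $\wt P-P=\mathcal A_z[E]$ with
\[
E=Q^{-1}\sigma_3Q-\sigma_3=\frac2{1-\alpha\beta}\begin{pmatrix}\alpha\beta&\beta\\-\alpha&-\alpha\beta\end{pmatrix}.
\]
Lemma~\ref{l:average} with $f=2u_0$, together with \eqref{beta}, therefore gives
\begin{equation}\label{jump}
|P(z)-\wt P(z)|\le\e^{CTh^2}\Big(\frac{c_2(\xi)}h+\frac{c_1(\xi)^2}{h^2}\Big),\qquad h\le|\eta|\le4h .
\end{equation}

\section{An additive Riemann--Hilbert problem}\label{s:rhp}

In this section we are in case (I), with $1\le q\le2$ and $\|c\|_q\le1$. The symbol $C_T$ stands for a constant of the form $\e^{CT}$. Let $\Gamma_j$ be the pair of lines $|\eta|=jh_0$, oriented so that the region $|\eta|>jh_0$ lies on the left.

\begin{lemma}\label{l:cauchy}
Let $X$ and $\wt X$ be analytic near, and polynomially bounded on, the sets $|\eta|\ge2h_0$ and $|\eta|\le2h_0$ respectively. Suppose that $X(\ii\eta)\to0$ as $\eta\to+\infty$ and that $J=X-\wt X\in L^2(\Gamma_2)$. Then
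\[
X(z)=\frac1{2\pi\ii}\int_{\Gamma_2}\frac{J(w)}{w-z}\dd w,\qquad|\eta|>2h_0 .
\]
\end{lemma}

\begin{proof}
Subtract the Cauchy integral from $X$ outside the strip and from $\wt X$ inside it. By Plemelj's formula the result is entire. The Cauchy integral is $\mathcal O(\operatorname{dist}(z,\Gamma_2)^{-1/2})$, so averaging over unit discs shows that this entire function has polynomial growth. It is a polynomial that tends to zero at $\ii\infty$, and so it vanishes.
\end{proof}

We evaluate such integrals at $z=\xi\pm\ii\kappa$, with $\kappa\ge1$ to be chosen, and write $X^\pm=X(\xi\pm\ii\kappa)$. For a function $\nu\ge0$, put
\[
\nu_{(1)}=\nu*\frac1{\kappa+|\cdot|},\qquad\nu_{(2)}=\nu*\frac\kappa{(\kappa+|\cdot|)^2}.
\]
If $\|J(w)\|_{L^p_x}\le\nu(\Re w)$ on $\Gamma_2$, then
\begin{equation}\label{Xbounds}
\|X^\pm\|_{L^p_x}\lesssim\nu_{(1)}(\xi),\qquad\|X^+-X^-\|_{L^p_x}\lesssim\nu_{(2)}(\xi).
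\end{equation}
Young's inequality gives
\begin{equation}\label{young}
\|\nu_{(2)}\|_q\lesssim\|\nu\|_q,\qquad\|\nu_{(1)}\|_{2q}\lesssim\kappa^{-1/4}\|\nu\|_q,\qquad\|\nu_{(1)}\|_\infty\lesssim\kappa^{-1/2}\|\nu\|_q .
\end{equation}

\begin{proposition}\label{p:envelope}
There is a function $c^T$, depending only on $c$ and $T$, that is an envelope of $u(t)$ for all $|t|\le T$ and satisfies $\|c^T\|_q\le C_T$.
\end{proposition}

\begin{proof}
Let $\delta=c_2+c_1^2$, so that $\|\delta\|_q+\|\delta\|_2\lesssim1$. By \eqref{jump}, Lemma~\ref{l:cauchy} applies to $X=P-\sigma_3$ and $\wt X=\wt P-\sigma_3$. Hence
\begin{equation}\label{Pbounds}
|P^\pm-\sigma_3|\le C_T\delta_{(1)},\qquad|P^+-P^-|\le C_T\delta_{(2)},\qquad|P^\pm_{11}-1|\le C_T\delta_{(1)}^2 .
\end{equation}
For the last bound we take $\kappa$ so large that $|P^\pm-\sigma_3|\le1$, and we use $P_{11}^2-1=-P_{12}P_{21}$.

Let $\partial_\pm=\partial_x+2\ii\xi\mp2\kappa$. The first equation in \eqref{Peq} gives the identity
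\begin{equation}\label{recover}
8\kappa u=-\partial_+\partial_-(P_{12}^+-P_{12}^-)-2\partial_-\big(u(P_{11}^+-1)\big)+2\partial_+\big(u(P_{11}^--1)\big).
\end{equation}
The kernels of $\square_\xi\partial_\pm$ and $\square_\xi\partial_+\partial_-$ are bounded by $C\kappa\br x^{-2}$ and $C\kappa^2\br x^{-2}$. In particular, by \eqref{embed},
\begin{equation}\label{local}
\|\square_\xi\partial_\pm(fg)\|_p\lesssim\kappa\min\big(\|f\|_{p,2}\|g\|_\infty,\ \|f\|_{\infty,2}\|g\|_p\big),\qquad p\in\{2,\infty\}.
\end{equation}
Applying $\square_\xi$ to \eqref{recover}, we obtain
\begin{equation}\label{env}
\|\square_\xi u(t)\|_\infty\le C_T\big(\kappa\delta_{(2)}+\|u(t)\|_{\infty,2}\,\delta_{(1)}^2\big)(\xi),
\end{equation}
with $C_T$ independent of $\kappa$. By \eqref{young},
\[
\|u(t)\|_{\infty,2}\le C_T\kappa+C_T\kappa^{-1/2}\|u(t)\|_{\infty,2}.
\]
This norm is finite, so choosing $\kappa=\e^{C'T}$ with $C'$ large gives $\|u(t)\|_{\infty,2}\le C_T$. Substituting this into \eqref{env} defines $c^T$.
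\end{proof}

\subsection{Dependence on the initial data}

Now let $u$ belong to a smooth one-parameter family of Schwartz solutions whose data all satisfy $\|u_0\|_{\infty,2}\le\epsilon$. A dot denotes the derivative with respect to the real parameter.

\begin{proposition}\label{p:lip}
For $p\in\{2,\infty\}$ and $|t|\le T$, we have $\|\dot u(t)\|_{p,q}\le C_T\|\dot u_0\|_{p,q}$.
\end{proposition}

By homogeneity we may assume that $\|\dot u_0\|_{p,q}\le1$. Put
\[
d(\xi)=\|\square_\xi\dot u_0\|_p,\qquad d_1=d*\br\cdot^{-1}+c_1,\qquad d_2=d*\br\cdot^{-2}.
\]
Then $\|d_1\|_{2q}+\|d_1\|_4+\|d_2\|_q\lesssim1$. The following estimates are proved in Appendix~\ref{a:var}.

\begin{lemma}\label{l:var}
For $|\eta|\ge h_0$,
\begin{equation}\label{dbeta}
\|\dot\beta\|_{p,1}\lesssim d_1(\xi),\qquad\|\dot\beta-R_z\dot u_0\|_{p,1}\lesssim c_1(\xi)d_1(\xi).
\end{equation}
There is a function $\rho\ge0$ with $\|\rho\|_1\lesssim1$ such that, for $\eta=3h_0$,
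\begin{equation}\label{dLam}
\|\dot\Lambda(\cdot+r)-\dot\Lambda\|_p\lesssim d_1(\xi)\br r,\qquad
\|\Re\dot\Lambda(\cdot+r)-\Re\dot\Lambda\|_p\lesssim d_1(\xi)+\rho(\xi)\br r .
\end{equation}
\end{lemma}

The variation of the phase $\Lambda$ must be treated separately. For $h_0\le\eta\le4h_0$ define
\[
\mu(z)=\int_\R\dot\Lambda(y,z)\mathcal G_z(y)\dd y,\qquad\mu(\bar z)=-\ov{\mu(z)} .
\]
This function is analytic and $\mathcal O(1/|z|)$. Let $\mu_{\rm out}$ be its Cauchy integral over $\Gamma_3$ for $|\eta|>3h_0$, and let $-\mu_{\rm in}$ be the same integral for $|\eta|<3h_0$. By moving the contour, $\mu_{\rm out}$ continues analytically to $|\eta|>h_0$, and
\[
\mu=\mu_{\rm out}+\mu_{\rm in},\qquad h_0<|\eta|<3h_0 .
\]
The function $\mu_{\rm out}$ is bounded for $|\eta|\ge2h_0$ and tends to zero at $\ii\infty$. The function $\mu_{\rm in}$ is bounded for $|\eta|\le2h_0$.

\begin{lemma}\label{l:phase}
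For $z\in\Gamma_2$, we have $\|\mu_{\rm in}(z)\|_{L^p_x}\le C_T$.
\end{lemma}

\begin{proof}
Extend $\dot\Lambda(y_\xi,w)$ to the lower half-plane by the same reflection as $\mu$. It is analytic and $\mathcal O(1/|w|)$ outside the strip. So we may subtract it from $\mu(w)$ without changing the integral that defines $\mu_{\rm in}(z)$. With $w=s+3\ii h_0$ and $f(s)=\mu(w)-\dot\Lambda(y_\xi,w)$, we get
\[
2\pi|\mu_{\rm in}(z)|=\Big|\int_\R\Big(\frac{f(s)}{w-z}+\frac{\ov{f(s)}}{\bar w-z}\Big)\dd s\Big|
\lesssim\int_\R\Big(\frac{|\Re f(s)|}{\br{s-\xi}}+\frac{|f(s)|}{\br{s-\xi}^2}\Big)\dd s .
\]
Split $f$ into $\mu(w)-\dot\Lambda(y_s,w)$ and $\dot\Lambda(y_s,w)-\dot\Lambda(y_\xi,w)$. By \eqref{dLam} and \eqref{gauss},
\[
\|f(s)\|_{L^p_x}\le C_Td_1(s)\br{s-\xi},\qquad\|\Re f(s)\|_{L^p_x}\le C_T\big(d_1(s)+\rho(s)\br{s-\xi}\big).
\]
Hence $\|\mu_{\rm in}(z)\|_{L^p_x}\le C_T(\|d_1\|_4+\|\rho\|_1)$.
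\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lip}]
Set
\[
K=\dot\Psi\Psi^{-1}(x,t;z),\qquad K(\bar z)=-K(z)^\dagger,\qquad\wt K=\int_\R\dot\Phi\Phi^{-1}(y,z)\,\mathcal G_z(y)\dd y .
\]
Then $K=\mathcal O(1/|z|)$ and $\dot P=[K,P]$. The function $\wt K$ is entire and has the same symmetry as $K$. To bound it, apply Duhamel's formula along the path $(y_\xi+r,0)\to(y_\xi,0)\to(x,t)$. As in \eqref{shift} and \eqref{crude}, this gives $\dot\Phi\Phi^{-1}=\mathcal O(\br\xi\e^{C|r|})$ for $|\eta|\le1$. So $\wt K$ is polynomially bounded in that strip.

Differentiate $\Psi(x,t;z)=\Phi Q\,\e^{(-\ii zy+\Lambda)\sigma_3}$ and average in $y$. The result is
\[
K=\wt K+\mathcal A_z[Q^{-1}\dot Q]+\mu P .
\]
Take $X=K-\mu_{\rm out}P$ and $\wt X=\wt K+\mu_{\rm in}\wt P$. On the upper line of $\Gamma_2$,
\[
X-\wt X=\mathcal A_z[Q^{-1}\dot Q]+\mu_{\rm in}(P-\wt P).
\]
On the lower line the first term is replaced by minus its adjoint at $\bar z$. The matrix $Q^{-1}\dot Q$ is the traceless part of
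\[
\frac1{1-\alpha\beta}\begin{pmatrix}-\beta\dot\alpha&\dot\beta\\ \dot\alpha&-\alpha\dot\beta\end{pmatrix}.
\]
Lemma~\ref{l:average} with $f=\dot u_0$, together with \eqref{dbeta}, \eqref{jump} and Lemma~\ref{l:phase}, gives
\[
\|X-\wt X\|_{L^p_x}\le C_T\nu(\xi)\quad\text{on }\Gamma_2,\qquad\nu=d_2+c_1d_1+\delta,\qquad\|\nu\|_q\lesssim1 .
\]
The case $(p,q)=(\infty,2)$ of this bound shows that Lemma~\ref{l:cauchy} applies for every $x$.

Now write
\[
\dot P=[X,P]=[X,\sigma_3]+[X,P-\sigma_3].
\]
The first commutator is off-diagonal. So \eqref{Xbounds} and \eqref{Pbounds} give
\[
\|\dot P_{12}^+-\dot P_{12}^-\|_p\le C_T\big(\nu_{(2)}+\delta_{(1)}\nu_{(1)}\big),\qquad\|\dot P_{11}^\pm\|_p\le C_T\delta_{(1)}\nu_{(1)} .
\]
We differentiate \eqref{recover} and use \eqref{local} together with $\|u(t)\|_{\infty,2}\le C_T$:
\[
\|\square_\xi\dot u(t)\|_p\le C_T\big(\kappa\nu_{(2)}+\kappa\delta_{(1)}\nu_{(1)}+\|\dot u(t)\|_{p,2}\,\delta_{(1)}^2\big)(\xi).
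\]
By \eqref{young} and \eqref{embed}, $\|\dot u(t)\|_{p,q}\le C_T\kappa+C_T\kappa^{-1/2}\|\dot u(t)\|_{p,q}$. A sufficiently large $\kappa=\e^{C'T}$ completes the proof.
\end{proof}

\section{Growth of the amplitude}\label{s:amp}

The Cauchy formula gives exponential bounds. To obtain a linear one we work with $\log|P|$.

\begin{proposition}\label{p:amp}
In case (II) of Assumption~\ref{ass}, $|u(x,t)|\lesssim T$.
\end{proposition}

\begin{proof}
Let $\tau=T^{-1/2}$ and $\Sigma=\{\xi\in\R:B(\xi)\ge\tau^2\}$. For $\xi\in\Sigma$ we have $h(\xi)^2\le2B(\xi)$. Recall that $P=(\Phi Q)\sigma_3(\Phi Q)^{-1}$. By Proposition~\ref{p:transport} and \eqref{Ptilde}, there is an absolute constant $C_0$ such that, for $\xi\in\Sigma$,
\begin{equation}\label{large}
\log|P|\le C_0TB(z)\quad(h\le\eta\le4h),\qquad\log|\wt P|\le C_0TB(z)\quad(0\le\eta\le4h).
\end{equation}
Define
\[
\Theta=\big(\log|P|-C_0TB\big)^+\quad(\eta\ge2\tau),\qquad\wt\Theta=\big(\log|\wt P|-C_0TB\big)^+\quad(0\le\eta\le4\tau),
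\]
with $\Theta=0$ outside $\Omega$. If $z\in\partial\Omega$ and $\eta\ge2\tau$, then $\xi$ lies in the interior of $\Sigma$, and $\Theta$ vanishes near $z$ by \eqref{large}. So $\Theta$ and $\wt\Theta$ are bounded, continuous and subharmonic on their domains. Also $\wt\Theta=0$ on $\R$.

Consider the lines $\eta=2\tau$ and $\eta=4\tau$. If $\xi\in\Sigma$, both functions vanish there. Otherwise $\tau\le h(\xi)\le\sqrt2\,\tau$, and \eqref{jump} applies with $Th^2\le2$. For $b\ge0$ the function $r\mapsto(\log r-b)^+$ is $1$-Lipschitz. Hence, on both lines,
\[
|\Theta-\wt\Theta|\le j(\xi):=C\big(T^{1/2}c_2+Tc_1^2\big)(\xi),\qquad\|j\|_1\lesssim T .
\]

Put $\vartheta(\xi)=\Theta(\xi+2\ii\tau)$. The maximum principles in the half-plane and in the strip give
\[
\Theta(\cdot+4\ii\tau)\le\omega_1*\vartheta,\qquad\wt\Theta(\cdot+2\ii\tau)\le\omega_2*\wt\Theta(\cdot+4\ii\tau).
\]
Here $\omega_1$ and $\omega_2$ are positive Poisson kernels, of mass $1$ and $1/2$ respectively. Therefore
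\[
\vartheta\le j+\omega_2*j+\omega_2*\omega_1*\vartheta .
\]
Since $\vartheta$ is bounded, this inequality can be iterated, and it yields $\|\vartheta\|_1\le3\|j\|_1$. Consequently, for large $\eta$,
\[
\log|P(\ii\eta)|\le C_0TB(\ii\eta)+\frac{3\|j\|_1}{\pi(\eta-2\tau)}\lesssim\frac T\eta ,
\]
where we used $\|c_1^{4/3}\|_1\lesssim1$.

On the other hand, \eqref{Peq} gives $P(\ii\eta)=\sigma_3(I+\sigma_3U/\eta)+\mathcal O(\eta^{-2})$. The matrix $\sigma_3U$ is Hermitian with eigenvalues $\pm|u|$. Thus $\eta\log|P(\ii\eta)|\to|u(x,t)|$ as $\eta\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

We first remove the smallness assumption. For $0<\lambda\le1$, the function $\lambda u(\lambda x,\lambda^2t)$ solves the NLS equation. If $u_0$ has the envelope $c$, then the rescaled datum has the envelope
\[
c^{[\lambda]}(\xi)=C\lambda\int_{|\lambda s-\xi|\le2}c(s)\dd s,\qquad\|c^{[\lambda]}\|_r\lesssim\lambda^{1/q}\|c\|_q\quad(r\ge q).
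\]
So Assumption~\ref{ass} holds for a value of $\lambda$ that depends only on $\|c\|_q$. For fixed $\lambda$, dilation is an isomorphism of each $M_{p,q}$, and both it and its inverse take integrable envelopes to integrable envelopes. For Schwartz data we conclude the following.
\begin{itemize}
\item[(a)] Given $c\in L^1$ and $T$, all solutions whose data have the envelope $c$ share an integrable envelope on $[-T,T]$. This is Proposition~\ref{p:envelope} with $q=1$.
\item[(b)] Estimate \eqref{lip} holds. Integrate Proposition~\ref{p:lip} along the segment joining the two data.
\item[(c)] Estimate \eqref{linear} holds. Use Proposition~\ref{p:amp} with $\lambda=\epsilon/(CA)$.
\end{itemize}
Next we remove the decay assumption.

\begin{lemma}\label{l:limit}
Let $c\in L^1$ and $T>0$. Every $u_0$ with the envelope $c$ generates a solution in $C([-T,T];M_{\infty,1})$. If such data converge locally uniformly, then their solutions converge locally uniformly on $\R\times[-T,T]$.
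\end{lemma}

\begin{proof}
Consider first any sequence of solutions that share an integrable envelope on $[-T,T]$ and whose data converge locally uniformly. Their high-frequency parts are uniformly small. By the equation, their low-frequency parts are uniformly Lipschitz in $(x,t)$. So a subsequence converges locally uniformly to a function $u$ with the same envelope.

After applying $\square_\xi$, Duhamel's formula involves only Schwartz kernels, and it passes to the limit. Each $\square_\xi u$ is then continuous in $t$ with values in $L^\infty$. By dominated convergence, $u$ is a solution in $C([-T,T];M_{\infty,1})$. By uniqueness, the whole sequence converges.

Now take a Schwartz function $\psi$ with $\psi(0)=1$ and frequencies in $[-1,1]$, and set
\begin{equation}\label{approx}
u_{0,n}=\psi(x/n)\int_{|s|\le n}\square_su_0\dd s .
\end{equation}
These Schwartz functions converge to $u_0$ locally uniformly, and
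\begin{equation}\label{approx2}
\|\square_\xi u_{0,n}\|_p\lesssim\int_{|s-\xi|\le3}\|\square_su_0\|_p\dd s .
\end{equation}
By (a) and the preceding argument, $u_0$ generates a solution with an integrable envelope that depends only on $c$ and $T$. The same argument then proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Existence is Lemma~\ref{l:limit}. The bound \eqref{linear} holds for the approximations \eqref{approx} by (c) and \eqref{approx2}, and it passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $q\le2$. For $u_0,v_0\in M_{\infty,1}$, apply (b) to the approximations \eqref{approx}, which depend linearly on the data. Then \eqref{approx2} and Fatou's lemma give \eqref{lip}. By density, the case $p=\infty$ extends $S_t$ uniquely to a jointly continuous flow on $M_{\infty,q}$. Frequency truncation and Fatou's lemma give \eqref{lip} for the extension.

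Let $2<q<\infty$; the case $q=\infty$ follows from this one. The obstruction is the phase rotation known from the periodic problem \cite{GO,OW}. If $u$ is a smooth $2\pi$-periodic solution and $\mathsf m$ is the mean of $|u_0|^2$, then $\e^{-2\ii\mathsf mt}u$ solves the renormalized equation. We use the theorem of Christ \cite{C}; see also \cite{GH}. It states that, for each ball in the space $\mathcal FL^q(\mathbb T)$ of distributions with Fourier coefficients in $\ell^q$, there is $t_0>0$ such that $u_0\mapsto\e^{-2\ii\mathsf mt}u$ extends to a continuous map from that ball to $C([0,t_0];\mathcal FL^q)$.

The data $u_{0,n}=1+n^{-1/2}\sum_{k=1}^n\e^{\ii kx}$ have $\mathsf m=2$. They converge to $1$ in both $\mathcal FL^q$ and $M_{\infty,q}$. Since $S_t1=\e^{\ii t}$, we get $\e^{-4\ii t}S_tu_{0,n}\to\e^{-\ii t}$. Hence $S_tu_{0,n}\to\e^{3\ii t}\ne S_t1$ for small $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
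The function $v=u-u_b$ must satisfy
\[
\ii v_t+\tfrac12v_{xx}=-\mathcal N(v)-f,\qquad\mathcal N(v)=|u_b+v|^2(u_b+v)-|u_b|^2u_b,
\]
where $f$ is smooth and supported in $|x|\le1$. On bounded time intervals, with constants depending on $u_b$ and $k$,
\[
\|\mathcal N(v)-\mathcal N(v')\|_2\le C(1+\|v\|_\infty+\|v'\|_\infty)^2\|v-v'\|_2,\qquad
\|\mathcal N(v)\|_{H^k}\le C(1+\|v\|_\infty)^2\|v\|_{H^k}.
\]
Strichartz estimates and contraction give a unique local solution in $C_tL^2\cap L^4_tL^\infty$. It depends continuously on $v(0)$, and its lifespan is bounded below in terms of $\|v(0)\|_2$. By Gronwall's inequality, $H^k$ regularity persists as long as this solution exists.

If $v(0)\in H^1\subset M_{\infty,1}$, then $u_b+v$ is the solution of Theorem~\ref{thm1}. So $\|v\|_\infty$ is bounded on bounded time intervals. By Gronwall's inequality the same is true of $\|v\|_2$, and $v$ is global. Let $v^0$ be the solution with $v^0(0)=0$. Estimate \eqref{lip} with $p=q=2$ bounds $\|v(t)-v^0(t)\|_2$ on $[-T,T]$ in terms of $T$, $u_b$ and $\|v(0)\|_2$ alone.

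For $v(0)\in L^2$, approximation by $H^1$ data transfers this bound to the local solution, which is therefore global. If $k\ge3$, then $v\in C(\R;H^3)\cap C^1(\R;H^1)$, so $u$ is classical.
\end{proof}

\subsection{Example of linear growth}

We use multi-breathers on the plane wave. Their peak height is known \cite{CANB}. What we need in addition is that a peak of height $N$ forms within a time proportional to $N$.

Recall the Darboux transformation \cite{MS}. Let $v_1,\dots,v_N$ be nonzero vector solutions of \eqref{lax} at distinct points $\ii\eta_j$, $\eta_j>0$, and set $G_{jk}=v_j^\dagger v_k/(\eta_j+\eta_k)$. Then
\begin{equation}\label{darboux}
u_N=u+2\sum_{j,k}(v_j)_1\,(G^{-1})_{jk}\,\ov{(v_k)_2}
\end{equation}
solves the NLS equation. Moreover, the matrix
\[
D(z)=I-\ii\sum_{j,k}\frac{v_j(G^{-1})_{jk}v_k^\dagger}{z+\ii\eta_k}
\]
maps solutions of the Lax pair for $u$ to solutions of the Lax pair for $u_N$. Both formulas are unchanged when the $v_j$ are multiplied by nonzero scalars.

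\begin{lemma}\label{l:breather}
There is an absolute constant $L$ with the following property. For each $N\ge1$ there are a smooth solution $u_N\in C(\R;M_{\infty,1})$ and a constant $\omega_N$ of modulus one such that
\[
|u_N(0,0)|\ge N+1,\qquad\|\e^{-\ii t}u_N(t)-\omega_N\|_{C_b^2}\le\e^{-N}\quad\text{for }t\le-LN .
\]
\end{lemma}

\begin{proof}
Take $u=\e^{\ii t}$, $\eta_j=\frac12+\frac j{4N}$ and $k_j=(1-\eta_j^2)^{1/2}$, so that $k_j\eta_j\ge2/5$. At $z=\ii\eta_j$ the Lax pair has the solutions
\[
\e^{\ii t\sigma_3/2}\,\e^{\pm\ii k_j(x+\ii\eta_jt)}\,b_j^\pm,\qquad b_j^\pm=(1,\pm\ii k_j-\eta_j)^\intercal .
\]
Let $v_j$ be the combination with $v_j(0,0)=(1,1)^\intercal$. Its coefficients $\frac12\big(1\pm\frac{1+\eta_j}{\ii k_j}\big)$ have equal moduli. So, up to a scalar,
\[
v_j=\e^{\ii t\sigma_3/2}(b_j^++\zeta_jb_j^-),\qquad\zeta_j=\e^{\ii\phi_j-2\ii k_jx+2k_j\eta_jt},\qquad\phi_j\in\R .
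\]

Let $\mathsf C_{jk}=1/(\eta_j+\eta_k)$, a positive definite matrix. At the origin $G=2\mathsf C$, and therefore
\[
u_N(0,0)-1=\sum_{j,k}(\mathsf C^{-1})_{jk}=\sum_{j,k}(\mathsf C^{-1})_{jk}\mathsf C_{kj}(\eta_j+\eta_k)=2\sum_j\eta_j\ge N .
\]
By Cauchy's determinant formula,
\[
(\mathsf C^{-1})_{jj}=2\eta_j\prod_{k\ne j}\Big(\frac{\eta_j+\eta_k}{\eta_j-\eta_k}\Big)^2\le2\Big(\frac{(6N)^{N-1}}{(j-1)!\,(N-j)!}\Big)^2\le C^N .
\]
We have $G=\Delta_1^\dagger\mathsf C\Delta_1+\Delta_2^\dagger\mathsf C\Delta_2$, where $\Delta_i$ is the diagonal matrix with entries $(v_j)_i$. It follows that $|G^{-1}|\le\operatorname{tr}\mathsf C^{-1}\le C^N$ whenever all $|v_j|\ge1$. Normalizing the $v_j$ to unit length shows that $u_N$ and all its derivatives are bounded.

By \eqref{darboux}, $\e^{-\ii t}u_N=\mathcal R(\zeta)$, where $\mathcal R$ is rational in $\zeta_j$ and $\bar\zeta_j$. On the set $\max|\zeta_j|\le1/4$ we have $1\le|b_j^++\zeta_jb_j^-|\le2$. So the first and second derivatives of $\mathcal R$ are bounded by $C^N$ there. For $t\le-2$ this gives
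\[
\|\e^{-\ii t}u_N(t)-\mathcal R(0)\|_{C_b^2}\le C^N\e^{4t/5}.
\]
If $L$ is large, the right-hand side is at most $\e^{-N}$ for $t\le-LN$.

Finally, $\e^{\ii t}\mathcal R(0)$ is the Darboux transform obtained with all $\zeta_j=0$. In that case $D(z)$ is independent of $x$, so the old and new matrices $\mathcal L$ are conjugate. Comparing their determinants gives $|\mathcal R(0)|=1$, and we take $\omega_N=\mathcal R(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose $\tau_N>0$ such that $|u_N(0,t)|\ge N+\frac12$ for $|t|\le\tau_N$. Cover $[LN,L(N+1)]$ by finitely many intervals $I=[s-\tau_N,s+\tau_N]$ with $s\ge LN$. For each of them, a unimodular multiple of $u_N(x,t-s)$ has initial value $1+f_I$, with $\|f_I\|_{C_b^2}\le\e^{-N}$.

Data with $\|u_0-1\|_{C_b^2}\le1$ share an integrable envelope. So, by Lemma~\ref{l:limit}, there is $r_I$ such that every such datum that equals $1+f_I$ on $[-r_I,r_I]$ satisfies $|S_tu_0(0)|\ge N$ for $t\in I$.

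Cut off each $f_I$ smoothly between $|x|=r_I$ and $|x|=r_I+1$. For all $N\ge N_0$ and all the corresponding $I$, translate these functions to disjoint intervals, and let $u_0-1$ be their sum. Then $u_0$ is smooth, it tends to $1$ at infinity, and $\|u_0-1\|_{C_b^2}\lesssim\e^{-N_0}$. Take $N_0$ so large that this norm is less than $\min(1,\delta)$. By translation invariance, $\|S_tu_0\|_\infty\ge N$ for $LN\le t\le L(N+1)$ and every $N\ge N_0$.
\end{proof}

\begin{remark}
In Lemma~\ref{l:breather}, a perturbation of size $\e^{-N}$ reaches size $N$ in time $LN$. So the exponential factor in \eqref{lip} is also necessary for $(p,q)=(\infty,1)$.
\end{remark}

\appendix
\section{Appendix}

\subsection{Proof of Proposition~\ref{p:weyl}}\label{a:weyl}

\emph{Construction of $\beta$.}
Multiplying $u_0$ and $\beta$ by $\e^{2\ii\xi y}$ reduces the estimates to the case $\xi=0$. We abbreviate $h=h(0)$, $c_1=c_1(0)$ and $\gamma=c_1/h$. We work in the Banach space with norm
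\[
[f]=\int_\R\frac{\|\square_sf\|_\infty}{\br s}\dd s\lesssim\|f\|_{\infty,2}.
\]
Note that $[u_0]=[\bar u_0]\le c_1$.

The kernel of $R_z$ has $L^1$ norm $1/(2|\eta|)\le1/(2h)$. For $|s|\ge3$, the symbol of $R_z$ and its derivatives are bounded by $C/|s|$ on the frequency support of $\square_s$, uniformly in $\eta$. Hence
\begin{equation}\label{Rs}
\|R_z\square_sf\|_p\lesssim\begin{cases}h^{-1}\|\square_sf\|_p,&|s|\le3,\\ |s|^{-1}\|\square_sf\|_p,&|s|\ge3.\end{cases}
\end{equation}
Split $R_z=R^0+R^1$ according to these two ranges of $s$. Then $R^0f$ has frequencies in $[-4,4]$, and
\[
\|R^0f\|_{\infty,1}\lesssim[f]/h,\qquad\|R^1f\|_{\infty,1}\lesssim[f].
\]
If $g$ has frequencies in $[-8,8]$, then $[\bar u_0g]\lesssim c_1\|g\|_\infty$. For general $g$, \eqref{product} gives $[\bar u_0g]\lesssim\epsilon\|g\|_{\infty,1}$. We use the first bound for the terms that contain only $R^0$, and the second for the others. This gives
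\[
[\bar u_0R_zf]\lesssim(\gamma+\epsilon)[f],\qquad[\bar u_0\,R_zf\,R_zg]\lesssim(\gamma+\epsilon)[f][g]/h .
\]
By Lemma~\ref{l:h}, $\gamma$ is small. So $f\mapsto u_0+\bar u_0(R_zf)^2$ is a contraction of the ball $[f]\le2c_1$, and its fixed point satisfies $[f-u_0]\lesssim c_1^2/h$. The function $\beta=R_zf$ then obeys \eqref{beta}, and $[\bar u_0\beta]\lesssim c_1$.

For $|s|\ge3$, the function $\square_sg$ has a primitive bounded by $C\|\square_sg\|_\infty/|s|$. Therefore $|\int_y^{y+r}g|\lesssim[g]\br r$. Applying this to $g=\bar u_0\beta$ at $z$ and at $\bar z$ proves \eqref{Lam}.

\emph{Identification with the Jost solutions.}
For $z\in\ov\Omega$, the functions $\alpha$ and $\beta$ are Schwartz in $y$ and satisfy
\[
\beta_y=-2\ii z\beta+u_0+\bar u_0\beta^2,\qquad\alpha_y=2\ii z\alpha-\bar u_0-u_0\alpha^2 .
\]
Put $\Lambda_\ell=\int_{-\infty}^yu_0\alpha$ and $\Lambda_r=\int_y^\infty\bar u_0\beta$. The vectors
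\[
\e^{-\ii zy+\Lambda_\ell}(1,\alpha)^\intercal,\qquad\e^{\ii zy+\Lambda_r}(\beta,1)^\intercal
\]
solve \eqref{zs} and have the Jost asymptotics. So they equal $W_1^\ell$ and $W_2^r$ at $t=0$. This proves the analyticity of $\alpha$ and $\beta$, and it shows that they are $\mathcal O(1/|z|)$. It also gives
\[
a^{1/2}=\e^{(\Lambda_\ell+\Lambda_r)/2}\sqrt{1-\alpha\beta},
\]
which is bounded away from zero and equals $1+\mathcal O(1/|z|)$. Formula \eqref{Psi0} and the decay statements follow.

\emph{The real part of $\Lambda$.}
Every vector solution $v$ of \eqref{zs} satisfies $\partial_y|v|^2=2\eta(|v_1|^2-|v_2|^2)$. Applying this to the two vectors above, we find
\begin{equation}\label{density}
\partial_y\Big(\Re\Lambda+\frac14\log\frac{1+|\alpha|^2}{1+|\beta|^2}\Big)=-\eta\Big(\frac{|\alpha|^2}{1+|\alpha|^2}+\frac{|\beta|^2}{1+|\beta|^2}\Big).
\end{equation}
Together with \eqref{beta}, this proves \eqref{ReLam}.\qed

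\subsection{Proof of Lemma~\ref{l:var}}\label{a:var}

Here $h=h_0$ is an absolute constant. Returning to general $\xi$, estimate \eqref{Rs} reads
\begin{equation}\label{Rs2}
\|R_z\square_sf\|_p\lesssim\br{s-\xi}^{-1}\|\square_sf\|_p .
\end{equation}
In particular, $R_z$ is bounded from $M_{p,2}$ to $M_{p,1}$, and $\|R_z\dot u_0\|_{p,1}\lesssim d_1$.

Being given by a ratio of Jost components, $\beta$ depends smoothly on the parameter. Its derivative is a Schwartz function satisfying
\[
\dot\beta-R_z\dot u_0=R_z\big(\ov{\dot u_0}\,\beta^2+2\bar u_0\beta\dot\beta\big).
\]
By \eqref{product} and \eqref{beta}, the right-hand side has $M_{p,1}$ norm at most $C(c_1^2+\epsilon c_1\|\dot\beta\|_{p,1})$. Since $c_1\le d_1$ and $c_1\lesssim\epsilon$, this proves \eqref{dbeta}.

Next, $\partial_y\Lambda=\frac12(u_0\alpha+\bar u_0\beta)$. So \eqref{product} gives $\|\partial_y\dot\Lambda\|_{p,2}\lesssim d_1$, and \eqref{embed} gives the first bound in \eqref{dLam}.

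For the second bound, differentiate \eqref{density} with respect to the parameter and integrate over $[y,y+r]$. The boundary terms have $L^p$ norm at most $Cc_1d_1\lesssim d_1$. The integrand is bounded by $C(|\alpha\dot\alpha|+|\beta\dot\beta|)$. By Cauchy--Schwarz on unit intervals and \eqref{embed}, its integral has $L^p$ norm at most $C\rho(\xi)\br r$, where
\[
\rho(\xi)=\sum_\pm\|\beta(\cdot,\xi\pm3\ii h_0)\|_{\infty,2}\,\|\dot\beta(\cdot,\xi\pm3\ii h_0)\|_{p,2}.
\]
By \eqref{Rs2}, \eqref{beta} and \eqref{dbeta},
\[
\|\beta\|_{\infty,2}\lesssim\big(c^2*\br\cdot^{-2}\big)^{1/2}+c_1^2,\qquad
\|\dot\beta\|_{p,2}\lesssim\big(d^2*\br\cdot^{-2}\big)^{1/2}+c_1d_1 .
\]
Both right-hand sides are bounded in $L^2_\xi$, because $c,d\in L^2$ and $c_1,d_1\in L^4$. Hence $\|\rho\|_1\lesssim1$.\qed

\end{document}
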